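\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\slt}{\mathfrak{sl}(2,\R)}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title{The Lichnerowicz conjecture for semisimple conformal groups of submaximal rank}
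\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A semisimple Lie group acting conformally on a closed pseudo-Riemannian manifold of signature $(p,q)$, $p\le q$, has real rank at most $p+1$. We prove the pseudo-Riemannian Lichnerowicz conjecture for all smooth closed manifolds whose conformal group contains a semisimple subgroup of real rank at least $p$. If such a manifold is not conformally flat, then the non-compact part of the subgroup is locally isomorphic to $SL(2,\R)^p$ and acts locally freely, and the whole conformal group preserves a metric. Flatness under a hypothesis on the rank alone was previously known for rank $p+1$ and in Lorentzian signature. The bound is optimal: for $p\ge2$ and $(p,q)\ne(3,3)$ there are non-flat closed manifolds with an essential semisimple group of rank $p-1$.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth closed connected pseudo-Riemannian manifold of signature $(p,q)$, where $p\le q$ and $n=p+q\ge3$. The diffeomorphisms which multiply $g$ by a positive function form a Lie group $\Conf(M)$. A subgroup is called {\it essential} if it preserves no metric in the conformal class. By the theorem of Ferrand and Obata \cite{Fe,Ob}, the round sphere is the only closed Riemannian manifold with essential conformal group. D'Ambra and Gromov \cite{DG} asked whether an essential conformal group forces conformal flatness in every signature. This is the {\it pseudo-Riemannian Lichnerowicz conjecture}. C. Frances \cite{Fr} found counterexamples for all $p\ge2$, which leaves the problem of deciding for which groups it holds.

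For a semisimple group the basic measure of size is the real rank. R. Zimmer \cite{Zi} proved that it is at most $p+1$. Simple groups of rank exactly $p+1$ were studied by U. Bader and A. Nevo \cite{BN} and by C. Frances and A. Zeghib \cite{FZ}. In that case $M$ is a quotient of the universal cover of the flat model, and \cite{BFM} extends this to other groups and geometries. Below the maximal rank, V. Pecastaing proved the conjecture for Lorentzian manifolds with a conformal action of $SL(2,\R)$ \cite{P1}, and he obtained flatness for classical groups of rank one when $p$ is as small as possible \cite{P2}. Transitive semisimple groups were treated by M. Belraouti, M. Deffaf and A. Zeghib \cite{BDZ}.

At rank $p$ there is no longer a single model. Groups of this rank act essentially on Hopf manifolds $(\R^{p,q}\setminus0)/\mathbb Z$, and isometrically on many non-flat manifolds. We prove that the conjecture still holds, for every $p\ge1$.

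\medskip
\begin{it}
Suppose that a connected semisimple Lie group $G$ without compact factors, of real rank at least $p$, acts conformally and locally faithfully on $M$. If $M$ is not conformally flat, then $G$ is locally isomorphic to $SL(2,\R)^p$, the action is locally free, and $\Conf(M)$ preserves a metric in the conformal class.
\end{it}
\medskip

We make no assumption of analyticity or transitivity. The case $p=1$ is the theorem of \cite{P1}, of which we obtain a new proof. The conjecture fails for semisimple groups of rank $p-1$.

The main step is to follow the {\it direction} of the tractor curvature along an orbit. This direction has limits even where the curvature tends to zero. After averaging over a maximal unipotent subgroup the limits are highest weight vectors, and in most cases this forces the curvature to grow exponentially, which is impossible on a closed manifold. Computing growth rates on a projective bundle is an idea of Furstenberg \cite{Fu1}. The study of isotropy algebras and of the metric induced on orbits follows \cite{Zi,BN}, and linear relations between Lyapunov exponents of conformal actions were used for lattices in \cite{P3}.

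Section \ref{back} collects the facts that we need about tractors, semisimple groups and Lyapunov exponents. Section \ref{ex} gives the examples of rank $p-1$. In Section \ref{meas} we describe the action at typical points of an invariant measure. In Section \ref{flat} we prove the theorem and list some remaining questions.

\section{Background}\label{back}
From now on $p\ge1$ is the number of negative directions. The group $G$ is connected and semisimple without compact factors, has real rank $r$, and acts conformally and locally faithfully on $M$. We write $\g=\fs_1\oplus\dots\oplus\fs_m$ for the decomposition of its Lie algebra into simple ideals, and $\g_x$ for the isotropy algebra at $x$.

\subsection{Tractors}
We refer to \cite{BEG,CS}. The standard tractor bundle $\T\to M$ carries a metric of signature $(p+1,q+1)$, a null line subbundle $\ell$ and a metric connection $\nabla$, all preserved by $\Conf(M)$. The connection gives identifications
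$$TM=\Hom(\ell,\ell^\perp/\ell)=\so(\T)/\fp(\ell),\qquad T^*M=\ell\wedge\ell^\perp\subset\so(\T),$$
where $\fp(\ell)$ is the stabilizer of $\ell$. The conformal class becomes an invariant inner product $\mathbf g$ on $TM$ with values in $\ell^{-2}$. The curvature $\kappa$ of $\nabla$ vanishes identically if and only if $M$ is conformally flat. It is a section of
$$\K(\ell)=\Lambda^2(\ell\wedge\ell^\perp)\otimes\fp(\ell)\ \subset\ \Lambda^2\so(\T)\otimes\so(\T).$$
We use the same notation for an arbitrary null line in a fibre $V=\T_x$.

\begin{lemma}\label{line}
If $\ell\ne\ell'$ are null lines in $V$, then $\K(\ell)\cap\K(\ell')=0$. Hence an element of $O(V)$ which fixes a non-zero vector of $\K(\ell)$ preserves $\ell$.
\end{lemma}
\begin{proof}
The spaces $\ell\wedge V$ and $\ell'\wedge V$ meet in a line, so their second exterior powers meet in $0$.
\end{proof}

For $X\in\g$ the operator $\iota(X)=\nabla_X-\mathcal L_X$ is a section of $\so(\T)$. This defines a $G$-equivariant family of linear maps $\iota_x:\g\to\so(\T_x)$. They are injective, since a conformal vector field is determined by its adjoint tractor at one point \cite{Ca}. The class of $\iota_x(X)$ modulo $\fp(\ell)$ is $X(x)$. If $Z\in\g_x$, then $\exp(tZ)$ acts on $\T_x$ as $\exp(t\iota_xZ)$, and equivariance gives
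\begin{equation}\label{iso}
[\iota_xZ,\iota_xX]=\iota_x[Z,X]\qquad(Z\in\g_x,\ X\in\g).
\end{equation}
We omit the subscript $x$ when the point is fixed.

If an ideal $\fs$ of $\g$ vanishes at $x$, then its action near $x$ is linear in a suitable chart. Indeed, by complete reducibility $\iota(\fs)$ preserves a null line transverse to $\ell^\perp$, and the corresponding normal coordinates of the Cartan connection are equivariant.

\subsection{Semisimple groups}
Fix an Iwasawa decomposition $G=KAN$, put $B=AN$, and let $\fa^+\subset\fa$ be the open Weyl chamber. By a {\it root vector} we mean a non-zero element $e$ of the restricted root space of a positive root $\alpha$. It belongs to an $\mathfrak{sl}_2$-triple $(e,h_\alpha,f)$, where $h_\alpha\in\fa$ is the coroot and $f$ has weight $-\alpha$. These triples generate $\g$. A functional $\omega\in\fa^*$ is {\it dominant} if all $\omega(h_\alpha)\ge0$, and {\it integral} if all $\omega(h_\alpha)\in\mathbb Z$. A non-zero dominant functional is positive on $\fa^+$.

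We use two standard facts about finite-dimensional representations, see \cite{Fu2}.
\begin{itemize}
\item[(F1)] A vector which is fixed by $B$, or whose $G$-orbit is bounded, is fixed by $G$. In particular, a continuous equivariant map from a compact $G$-space to a $G$-module takes $G$-fixed values.
\item[(F2)] Every orbit of a unipotent one-parameter group in a projective space converges to a fixed point. By Poincar\'e recurrence, a probability measure on a projective space or Grassmannian which is invariant under a connected unipotent group is supported on fixed points.
\end{itemize}

The map $\iota$ need not be a homomorphism. The following lemma is a sufficient substitute.

\begin{lemma}\label{triple}
Let $e\in\g_x$ be a root vector, with triple $(e,h_\alpha,f)$. Then $(\iota e,\iota h_\alpha)$ extends to an $\mathfrak{sl}_2$-triple in $\so(\T_x)$. If this triple preserves $\ell_x$, then $f\in\g_x$.
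\end{lemma}
\begin{proof}
By \eqref{iso} we have $\iota h_\alpha=[\iota e,\iota f]$ and $[\iota h_\alpha,\iota e]=2\iota e$. The first claim is now Morozov's lemma \cite[Ch.~VIII, \S11]{Bo}. If the triple preserves $\ell_x$, then $h_\alpha\in\g_x$ and the triple acts on $T_xM$. By \eqref{iso} the vector $f(x)$ has weight $-2$ and is annihilated by $\iota e$. Hence it is zero.
\end{proof}

We call these the {\it lifted triples} at $x$. In any representation of $\so(\T_x)$, an eigenvector of $\iota h_\alpha$ annihilated by $\iota e$ has a non-negative integer eigenvalue. If this eigenvalue is zero, the whole lifted triple annihilates the vector.

\begin{definition}
Let $\beta_x(X,Y)=\mathbf g(X(x),Y(x))$ for $X,Y\in\g$. Let $c_i$ be the trace of $\beta|_{\fs_i}$ with respect to the Killing form, and put $D=c_1\cdots c_m$. Let $U$ be the set of points $x$ at which $\beta_x$ is non-degenerate and $\Ad G$-invariant.
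\end{definition}
Thus $D$ is a $G$-invariant section of $\ell^{-2m}$. Where $D\neq0$, the metric $g_D=|D|^{-1/m}\mathbf g$ belongs to the conformal class and is $G$-invariant. The set $U$ is $G$-invariant, and $\g_x=0$ on $U$.

\subsection{Lyapunov exponents}\label{lyap}
Let $\hat M$ be a compact metrizable $B$-space with a continuous equivariant map to $M$, and let $\nu$ be a $B$-invariant probability measure on $\hat M$. Bundles on $M$ are pulled back to $\hat M$ and given auxiliary continuous norms. Apply the Oseledets theorem for actions of $\R^r$ \cite{BRW} to the $A$-ergodic components of $\nu$. At almost every $z\in\hat M$, lying over $x\in M$, the space $V=\T_x$ splits into subspaces $V_\varepsilon$, $\varepsilon\in\fa^*$, such that
$$\log\|\exp(h)v\|=\varepsilon(h)+o(|h|)\qquad(0\ne v\in V_\varepsilon,\ h\in\fa,\ h\to\infty).$$
Let $L(h)$ be the operator which acts on $V_\varepsilon$ as $\varepsilon(h)$. We call $z$ {\it typical} if it lies in the set of full measure on which the statements under discussion hold.

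The operators $L(h)$ and $\ad h$ act on the fibre of every invariant subquotient of a tensor product of copies of $\T$, $\g$ and their duals. Their joint eigenvalues are the Lyapunov functionals of that bundle, and we call them {\it exponents}. An $A$-invariant measurable line is an eigenline. Its exponent is zero if it is spanned by an invariant section, by recurrence. Applied to the tractor metric and to $\iota$, this gives $L(h)\in\so(V)$ and
\begin{equation}\label{L}
[L(h),\iota X]=\iota[h,X]\qquad(h\in\fa,\ X\in\g).
\end{equation}
It also follows from the definition that
\begin{equation}\label{Lfix}
L(h)=\iota h\quad\text{if $h\in\fa\cap\g_x$ and $\iota h$ is diagonalizable over $\R$.}
\end{equation}
By (F2), at a typical point $\g_x$ and $\beta_x$ are $\Ad N$-invariant.

A continuous $B$-equivariant line bundle on $\hat M$ defines the additive cocycle $\sigma(b,z)=\log(\|bv\|/\|v\|)$, where $v$ spans the fibre at $z$. The integral $\int\sigma(\exp h,z)\,d\nu$ is the mean value at $h$ of the exponent of this bundle.

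\begin{lemma}\label{avg}
Let $\sigma:B\times\hat M\to\R$ be a continuous additive cocycle and let $h_0\in\fa^+$. Suppose that there are a probability measure $\mu$ and a constant $C$ such that $\int\sigma(b,z)\,d\mu\le C$ for all $b\in B$. Then there is a $B$-invariant probability measure $\nu$ with $\int\sigma(\exp h_0,z)\,d\nu\le0$.
\end{lemma}
\begin{proof}
Put $a_t=\exp(th_0)$. Let $du$ be the normalized Haar measure on a relatively compact open set $N_1\subset N$, and let
$$\nu_T=\frac1T\int_0^T\!\!\int_{N_1}(a_tu)_*\mu\;du\,dt .$$
A weak limit $\nu_\infty$ as $T\to\infty$ is $a_t$-invariant. It is also $N$-invariant, because $a_{-t}u'a_t\to1$ for each $u'\in N$. The function $\phi(t)=\iint\sigma(a_tu,z)\,d\mu\,du$ is at most $C$, and
$$\int\sigma(a_1,z)\,d\nu_T=\frac1T\int_0^T\big(\phi(t+1)-\phi(t)\big)dt\le\frac1T\Big(C-\int_0^1\phi\Big).$$
Hence $\int\sigma(a_1,z)\,d\nu_\infty\le0$. For $a\in A$ the measure $a_*\nu_\infty$ is again $N$-invariant. It gives the same integral, since $\sigma(a_1,az)-\sigma(a_1,z)=\sigma(a,a_1z)-\sigma(a,z)$. Averaging over large cubes in $A$ yields $\nu$.
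\end{proof}

\section{Two motivating examples}\label{ex}
We first show that a hypothesis on the rank is needed. Let $2\le p\le q$ and $(p,q)\ne(3,3)$. On $\R^2\times\R^2\times\R^{p-2,q-2}$ consider
$$\tilde g=2\,dx_1d\xi_1+2\,dx_2d\xi_2+(x_1dx_2-x_2dx_1)^2+\langle dw,dw\rangle .$$
The substitution $\xi_1'=\xi_1-x_1x_2^2$, $\xi_2'=\xi_2+\frac12x_1^2x_2$ turns this into
$$2\,dx_1d\xi_1'+2\,dx_2d\xi_2'+3x_2^2\,dx_1^2+\langle dw,dw\rangle .$$
Up to scaling the coordinates this is the metric of Frances, whose Weyl tensor vanishes nowhere \cite{Fr}. The map $\gamma(x,\xi,w)=(2x,8\xi,4w)$ multiplies $\tilde g$ by $16$. Thus the quotient of the complement of the origin by $\gamma$ is a closed non-flat conformal manifold. It lies on the boundary of the two-parameter family in \cite{Fr}.

For this choice of $\gamma$, the isometries $(x,\xi,w)\mapsto(Sx,(S^t)^{-1}\xi,Rw)$, with $S\in SL(2,\R)$ and $R\in SO_0(p-2,q-2)$, commute with $\gamma$. They form a group whose non-compact semisimple part has rank $p-1$. For $S=\operatorname{diag}(2,\frac12)$, the map $\gamma^{-1}S$ fixes the point $((1,0),0,0)$ and multiplies the metric there by $\frac1{16}$. So the action is essential.

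There are also examples with a simple group. Let $p\ge2$ and $q\ge p+2$, and consider the plane wave
$$2\,dz\,d\zeta+y^2dz^2+dy^2+\langle dw,dw\rangle,\qquad z\in\R/\mathbb Z,\quad w\in\R^{p-1,q-2},\quad(\zeta,y,w)\ne0 .$$
It is nowhere conformally flat, because the Hessian of $y^2$ is not a multiple of $dy^2+\langle dw,dw\rangle$. Its quotient by the homothety $(\zeta,y,w)\mapsto(4\zeta,2y,2w)$ is closed and carries an action of $SO_0(p-1,q-2)$. An element which doubles a null vector $w$ shows, as before, that the action is essential. We have proved the following.

\begin{theorem}\label{sharp}
For $2\le p\le q$ and $(p,q)\ne(3,3)$ there is a closed real-analytic manifold of signature $(p,q)$, nowhere conformally flat, with an essential conformal action of a semisimple group of real rank $p-1$. If $q\ge p+2$, the group can be chosen simple.
\end{theorem}

\section{Typical points}\label{meas}
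In the rest of the paper $r\ge p$. In this section $\nu$ is as in Section \ref{lyap}, and $z$ is a typical point over $x$.

Let $\lambda$ be the exponent of $\ell$. Since $\ell^\perp/\ell$ has signature $(p,q)$, its exponents can be listed as $\pm\mu_1,\dots,\pm\mu_p$, followed by $q-p$ zeros. The exponents of $T_xM$ are obtained by subtracting $\lambda$. By \eqref{L}, the evaluation $\g\to T_xM$ intertwines $\ad h$ and $L(h)$, and $L$ is injective. Therefore $\lambda,\mu_1,\dots,\mu_p$ span $\fa^*$, and our assumption gives:
\begin{equation}\label{rel}
\text{the linear relations among $\lambda,\mu_1,\dots,\mu_p$ form a space of dimension $p+1-r\le1$.}
\end{equation}

\subsection{The case $\lambda=0$}

\begin{proposition}\label{zero}
Suppose that $\lambda=0$. Then $r=p$, and $\g=\g'\oplus\g''$ is a sum of ideals with the following properties.
\begin{enumerate}
\item The form $\beta_x$ is $\Ad G$-invariant with kernel $\g''=\g_x$, and $\g'$ is a sum of copies of $\slt$.
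\item Write $T_xM=\g'\oplus T''$, where $T''$ is the orthogonal complement of the orbit. The non-zero weights of $\g''$ on $T''$ are simple, and up to sign they form a basis of $(\fa\cap\g'')^*$. The commutant of $\g''$ in $O(T'')$ is compact.
\item Let $\rho$ be the representation of $\g$ on $T_xM$ given by $\ad$ on $\g'$ and by the isotropy action of $\g''$ on $T''$. Then $L(h)$ acts on $T_xM$ as $\rho(h)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{rel}, $r=p$ and the $\mu_j$ form a basis of $\fa^*$. In particular the subspace of $T_xM$ of exponent zero is definite. As $\beta$ is an invariant section of $S^2\g^*\otimes\ell^{-2}$ and $\lambda=0$, the form $\beta_x$ is $A$-invariant. It is also $N$-invariant, hence $G$-invariant by (F1). Let $\g''$ be its kernel and $\g'$ the complementary ideal, and split $\fa$ and $\fn$ accordingly. The ideal $\g'$ embeds in $T_xM$, so its positive roots, counted with multiplicity, are linearly independent. Thus all its factors are $\slt$.

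Elements of $\fa''$ evaluate to null vectors of exponent zero, so $\fa''\subset\g_x$. Since $\g_x$ is $N$-invariant, it contains $[\fn,\fa'']=\fn''$. For a root vector $e\in\fn''$, the nilpotent operator $\iota e$ annihilates $\ell$, and so does $\iota h_\alpha=L(h_\alpha)$. Hence the lifted triple annihilates $\ell$, and $f\in\g_x$ by Lemma \ref{triple}. This shows $\g''\subset\g_x$. The opposite inclusion is clear, and (1) follows.

The positive roots of $\g'$ are among the $\pm\mu_j$ and span the annihilator of $\fa''$. The remaining $\mu_j$ therefore restrict to a basis of $(\fa'')^*$. By \eqref{Lfix} these give the non-zero weights of $T''$. Consequently $\fa''$ acts as a maximal split abelian subalgebra of $\so(T'')$, and its centralizer in $O(T'')$ is the product of $\exp\fa''$ and a compact group. The commutant of $\g''$ is an algebraic subgroup of this centralizer. If it were not compact, its Lie algebra would contain a non-zero element of $\fa''$, which is impossible. This proves (2).

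For $h\in\fa'$ the operator $L(h)$ is diagonalizable and commutes with $\iota(\g'')$, so it vanishes on $T''$ by (2). Together with \eqref{L} and \eqref{Lfix} this gives (3).
\end{proof}

\begin{proposition}\label{zeroline}
Let $\xi$ be a $B$-invariant measurable line in a tensor product of copies of $TM$ and $T^*M$, defined over an invariant Borel subset of $\hat M$. At a typical point with $\lambda=0$, the line $\xi$ is annihilated by $\rho(\fn)$. Hence its exponent is dominant, and it is zero only if $\rho(\g)$ annihilates $\xi$.
\end{proposition}
\begin{proof}
Consider the $G$-invariant Borel set of points of $M$ at which (1) and (2) of Proposition \ref{zero} hold for a given splitting $\g'\oplus\g''$. There are countably many isomorphism classes of orthogonal $\g''$-modules, so we may also fix the class $T_0''$ of $T''$. If $\g'\ne0$, we use the product of those $c_i$ which belong to $\g'$ to choose the scale of the metric invariantly on this set.

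Call an isomorphism $\varphi:\g'\oplus T_0''\to T_xM$ adapted if it is the evaluation on $\g'$ and a $\g''$-equivariant isometry onto $T''$ on the second summand. Adapted isomorphisms are unique up to the compact commutant $C$ of $\g''$. When $\g'=0$ there is also a scalar ambiguity, which has no effect on lines. If $\varphi$ is adapted at $x$ and $u\in N$, then $du\circ\varphi\circ\rho(u)^{-1}$ is adapted at $ux$.

Reading $\xi$ in an adapted frame thus gives an $N$-equivariant measurable map to $\mathbb P(W)/C$, where $W$ is a fixed tensor space. For each one-parameter subgroup of $N$, its fixed set in $\mathbb P(W)$ is closed and $C$-invariant, and it attracts every orbit by (F2). Recurrence in the compact metric space $\mathbb P(W)/C$ shows that $\xi$ is fixed almost everywhere. The last assertion follows from Proposition \ref{zero}(3) and (F1).
\end{proof}

\begin{cor}\label{notU}
Suppose that $\g\cong\slt^p$, $\lambda=0$ and $\g''\ne0$. Then $x\notin\overline U$.
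\end{cor}
\begin{proof}
By Proposition \ref{zero}(2), the non-zero weights of $T''$ are linearly independent up to sign. So every non-trivial irreducible summand is $\R^2$, $S^2\R^2$ or $\R^2\otimes\R^2$, the last for two different factors. The weights of a summand span the duals of the Cartan subalgebras of all factors acting on it. Hence no factor acts on two summands. In each of the three modules, every vector has a non-zero stabilizer in the sum of the factors which act. As $\g''$ acts linearly near $x$, all nearby points have non-zero isotropy.
\end{proof}

\subsection{The case $\lambda\ne0$}

\begin{proposition}\label{nonzero}
Suppose that $\lambda\ne0$. Then $\fn\subset\g_x$, the space $\iota(\fa)$ is abelian and diagonalizable over $\R$, and
$$L(h)=\iota h+\chi(h)E\qquad(h\in\fa).$$
Here $\chi\in\fa^*$, and $E\in\so(V)$ is diagonalizable over $\R$ and commutes with all lifted triples. Either $\chi=0$ and $E=0$, or $\chi\ne0$ and $E$ does not preserve $\ell$.
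\end{proposition}
\begin{proof}
Suppose that a root vector $e$ does not lie in $\g_x$. Since $\g_x$ is $N$-invariant, neither does $h_\alpha$ or $f$. So $\alpha,0,-\alpha$ are exponents of $T_xM$, and $\lambda+\alpha,\lambda,\lambda-\alpha$ are exponents of $\ell^\perp/\ell$. The middle one gives a relation, say $\mu_1=\lambda$. If $\lambda$ is not proportional to $\alpha$, the other two give a second relation $\mu_2+\mu_3=2\lambda$. If it is proportional, one of $\lambda\pm\alpha$ is a multiple of $\lambda$ of greater length, which again gives a second relation. This contradicts \eqref{rel}, so $\fn\subset\g_x$.

By \eqref{rel} again, the exponent $0$ has multiplicity at most one in $T_xM$. Hence $\fa\cap\g_x=\ker\chi$ for some $\chi\in\fa^*$, and $\iota(\fa)$ is abelian by \eqref{iso}. It is spanned by the operators $\iota h_\alpha$, which are diagonalizable by Lemma \ref{triple}. By \eqref{Lfix} the difference $L-\iota$ vanishes on $\ker\chi$, so it has the stated form, where we put $E=0$ if $\chi=0$. By \eqref{iso} and \eqref{L}, $E$ commutes with $\iota(\fa+\fn)$, and therefore with the lifted triples. It is diagonalizable because $L(h)$ and $\iota h$ commute. Finally, if $\chi(h)\ne0$, then $L(h)$ preserves $\ell$ and $\iota h$ does not.
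\end{proof}

In this subsection the word {\it weight} refers to $\iota(\fa)$. Let $\Lambda_x\subset\fa^*$ be the multiset of weights of $V$. We say that $h_0\in\fa^+$ {\it balances} $\Lambda_x$ if every non-zero dominant member of $\Lambda_x$ takes the value $1$ at $h_0$.

\begin{lemma}\label{blocks}
Suppose that $E\ne0$. Then some $h_0\in\fa^+$ balances $\Lambda_x$. After rescaling $E$ and $\chi$, the eigenvalues of $E$ lie in $\{-1,0,1\}$. If the eigenspace for $1$ or $-1$ contains a non-zero vector of weight zero, then both these eigenspaces are lines of weight zero.
\end{lemma}
\begin{proof}
Since $E$ commutes with $\iota(\fn)$, it does not lie in $\iota(\fa)$. So $\ft=\iota(\fa)\oplus\R E$ has dimension $r+1\ge p+1$, and it is a maximal split abelian subalgebra of $\so(V)$. Its non-zero eigenvalues on $V$ are simple and have the form $\pm\varepsilon_0,\dots,\pm\varepsilon_p$ for a basis $(\varepsilon_j)$ of $\ft^*$.

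A lifted triple for the root $\alpha$ centralizes $E$ and $\iota(\ker\alpha)$, and its Weyl element reverses $\iota h_\alpha$. Thus the restricted Weyl group $\mathcal W$ of $\g$, acting on $\ft\cong\fa\oplus\R$, permutes the $\pm\varepsilon_j$. Call its orbits on the set of pairs $\{\pm\varepsilon_j\}$ {\it blocks}. The space $\ft^*$ is the direct sum of the spans of the blocks. It is also the direct sum of the pairwise inequivalent irreducible $\mathcal W$-modules $\R$ and $\fa_i^*$, where $\fa_i=\fa\cap\fs_i$. So the blocks partition these summands. We call the block which contains $\R$ special.

The members of a non-special block vanish on $E$. They form a single $\mathcal W$-orbit, for otherwise the sum of one orbit would be a non-zero invariant vector. Hence such a block contributes exactly one dominant weight.

The members of the special block take two opposite non-zero values on $E$, which we normalize to $\pm1$. They form two opposite orbits. Their dominant restrictions to $\fa$ are $\omega$ and $-w_0\omega$ for some $\omega$, where $w_0$ is the longest element of $\mathcal W$. If zero occurs among the restrictions, then $\omega=0$, the block spans a line, and so it is a single pair. This proves the statements about $E$.

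Let $\varrho_i\in\fa_i$ be the element on which all simple roots of $\fs_i$ equal $1$. It is fixed by $-w_0$. Put $h_0=\sum t_i\varrho_i$, where $t_i>0$ depends only on the block of $\fa_i^*$. These constants can be chosen, one block at a time, so that $h_0$ balances $\Lambda_x$.
\end{proof}

For $h_0\in\fa^+$ let $c(h_0)>0$ be the minimum of $1$ and of the values at $h_0$ of all non-zero dominant integral functionals.

\begin{proposition}\label{growth}
Suppose that $\lambda\ne0$. Then $\lambda$ is dominant. Let $h_0\in\fa^+$, and assume that $h_0$ balances $\Lambda_x$ if $E\ne0$. Then, at a typical point, the exponent $\psi$ of a $B$-invariant measurable line in $\K(\ell)$ satisfies $\psi(h_0)\ge c(h_0)$.
\end{proposition}
\begin{proof}
By \eqref{L}, $\iota(\fn)$ consists of nilpotent operators, so it annihilates a generator $v$ of $\ell$. Decompose $v=v_{-1}+v_0+v_1$ into eigenvectors of $E$. A non-zero $v_k$ is annihilated by $\iota(\fn)$, so its weight $\lambda-k\chi$ is a dominant member of $\Lambda_x$. If $E=0$, this weight is $\lambda$. If $E\ne0$, at least two components are non-zero, and $\lambda$ is a convex combination of their weights. In both cases $\lambda$ is dominant.

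Let $\Psi$ span the given line. Over the fixed points of $N$ in $M$, the conditional measures of $\nu$ are $N$-invariant. By (F2), applied in the fibre $\K(\ell_x)$, the vector $\Psi$ is annihilated by $\iota(\fn)$. Let $v_+$ and $\Psi_+$ be the non-zero components of $v$ and $\Psi$ with the largest eigenvalues of $E$, and let $k$ be the eigenvalue of $\Psi_+$. Applying $\exp(tE)$ to the inclusion $\Psi\in\K(\R v)$ and letting $t\to+\infty$, we find that $v_+$ is null and
$$\Psi_+\in\K(\R v_+).$$
The vector $\Psi_+$ is annihilated by $\iota(\fn)$. Its weight $\omega=\psi-k\chi$ is therefore dominant and integral.

Suppose first that all non-zero components of $v$ have non-zero weight. Then $\chi(h_0)=0$. This is trivial if $E=0$, and otherwise $(\lambda-j\chi)(h_0)=1$ for two values of $j$. If $\omega=0$, then every lifted triple annihilates $\Psi_+$. By Lemma \ref{line} it preserves $\R v_+$, so $v_+$ has weight zero, a contradiction. Hence $\psi(h_0)=\omega(h_0)\ge c(h_0)$.

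Suppose next that a non-zero component has weight zero. It is not $v_0$, as $\lambda\ne0$. After changing the signs of $E$ and $\chi$ we may assume that it is $v_1=v_+$, so that $\lambda=\chi$. By Lemma \ref{blocks}, the eigenspaces of $E$ for $\pm1$ are lines of weight zero. Thus $v_{-1}=0$, since it would have weight $2\chi$. So $v_0\ne0$, and its weight $\chi$ satisfies $\chi(h_0)=1$. Now $E$ has eigenvalue $1$ on $v_1\wedge v_1^\perp$ and eigenvalues $0$ and $1$ on $\fp(\R v_1)$. Therefore $k\ge2$, and $\psi(h_0)=\omega(h_0)+k\ge2$.
\end{proof}

\section{Non-flat manifolds}\label{flat}
In the propositions of this section we assume that $r\ge p$ and that $M$ is not conformally flat.

\subsection{Locally free orbits}

\begin{proposition}\label{exist}
We have $\g\cong\slt^p$, and some $B$-invariant probability measure on $M$ gives full mass to $U$.
\end{proposition}
\begin{proof}
Let $\ev_i$ be the evaluation map of $\fs_i$, regarded as an invariant section of $\fs_i^*\otimes TM$. Its zero set is nowhere dense, so there is a point $y$ at which none of $\kappa,\ev_1,\dots,\ev_m$ vanishes. Let $\hat M$ be the closure of the $G$-orbit of
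$$z_0=([\kappa(y)],[\ev_1(y)],\dots,[\ev_m(y)])$$
in the fibre product of the corresponding projective bundles. It is compact and carries tautological line bundles $\xi_0,\xi_1,\dots,\xi_m$, with cocycles $\sigma_0,\sigma_1,\dots,\sigma_m$. The sections are invariant and $M$ is compact, so each $\sigma_i(b,z_0)$ is bounded above on $B$. For example, $\sigma_0(b,z_0)=\log(\|\kappa(by)\|/\|\kappa(y)\|)$.

Let $z\in\hat M$ lie over $x$, and let $i\ge1$. If $\fs_i\not\subset\g_x$, then $\xi_i$ is spanned by $\ev_i(x)$, and its exponent at a typical point is zero. If $\fs_i\subset\g_x$, a linearizing chart shows that $\xi_i$ is spanned by a map $X\mapsto X\cdot w$, with $0\ne w\in\fs_i\cdot T_xM$. Over the zero set of $\ev_i$ we may thus identify $\xi_i$ equivariantly with the line $\R w\subset TM$, which is not annihilated by $\fs_i$.

We now choose $h_0$. For each $j$, the polynomial $X\mapsto\tr\,\iota_x(X)^j$ depends continuously and equivariantly on $x$. By (F1) it is constant on $\overline{Gy}$. Hence so is the characteristic polynomial of $\iota_x(h)$, for each $h\in\fa$. It follows that $\Lambda_x$ is the same multiset $\Lambda$ at all points of $\overline{Gy}$ where $\iota_x(\fa)$ is abelian and diagonalizable over $\R$. If there are such points and $\Lambda$ can be balanced, let $h_0$ balance it. Otherwise take any $h_0\in\fa^+$. By Lemma \ref{blocks}, this choice satisfies the hypothesis of Proposition \ref{growth} for every $B$-invariant measure on $\hat M$.

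Choose $\delta>0$ with $\delta\sum_{i\ge1}\sup_z|\sigma_i(\exp h_0,z)|<c(h_0)$, and put $\sigma=\sigma_0+\delta\sum_{i\ge1}\sigma_i$. Lemma \ref{avg}, applied to the Dirac mass at $z_0$, gives a $B$-invariant measure $\nu$ for which the exponent of $\sigma$ at $h_0$ has non-positive mean.

At a typical point with $\lambda\ne0$, this exponent is positive by Proposition \ref{growth}. Consider a typical point with $\lambda=0$. The natural exact sequence
$$0\to\Lambda^2T^*M\otimes T^*M\to\K(\ell)\to\Lambda^2T^*M\otimes\mathfrak{co}(TM)\to0$$
identifies $\xi_0$ measurably with an invariant line in one of the outer terms. By Proposition \ref{zeroline} its exponent is dominant. By the same proposition, the exponent of $\xi_i$ is dominant and non-zero whenever $\fs_i\subset\g''$. So the exponent of $\sigma$ at $h_0$ is also positive when $\lambda=0$ and $\g''\ne0$.

Therefore the typical points with $\lambda=0$ and $\g''=0$ have positive measure. By Proposition \ref{zero} they lie over $U$, and $\g\cong\slt^p$. It remains to project $\nu$ to $M$, restrict it to $U$ and normalize.
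\end{proof}

An invariant form on $\slt$ is a multiple of the Killing form, so we now have $m=p$ and
\begin{equation}\label{U}
U=\overline U\cap\{D\ne0\}.
\end{equation}
Let $Y$ be the closure of the union of the supports of all $B$-invariant probability measures which give full mass to $U$. It is a non-empty compact $B$-invariant subset of $\overline U$.

\begin{proposition}\label{inside}
The set $Y$ is contained in $U$.
\end{proposition}
\begin{proof}
Otherwise $Y_0=Y\cap\{D=0\}$ is non-empty, by \eqref{U}. For each $j\ge1$ there is then a $B$-invariant probability measure $\nu_j$ on $U$ which gives positive mass to $S_j=\{\|D\|<1/j\}$.

Let $\sigma$ be the cocycle of $\ell^{2p}$. On $U$ it equals $\log\|D(x)\|-\log\|D(bx)\|$. Put $u=\min(0,\log(j\|D\|))$ and fix $b\in B$. On $S_j$ we have $\sigma(b,x)\le u(x)-u(bx)$, and outside $S_j$ we have $0\le u(x)-u(bx)$. The function $u-u\circ b$ is bounded by $|\sigma(b,\cdot)|$. Its integral vanishes, as one sees by truncating $u$ from below and using dominated convergence. Hence
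$$\int_{S_j}\sigma(b,x)\,d\nu_j\le0\qquad(b\in B).$$
A weak limit $\mu$ of the normalized restrictions $\nu_j|_{S_j}$ is supported on $Y_0$ and satisfies $\int\sigma(b,x)\,d\mu\le0$ for all $b$.

Fix any $h_0\in\fa^+$. By Lemma \ref{avg} there is a $B$-invariant probability measure on $Y_0$ for which $\lambda(h_0)$ has non-positive mean. Since $\lambda$ is dominant by Proposition \ref{growth}, it vanishes almost everywhere. At a typical point $x$ we have $\g''\ne0$, because $D(x)=0$. Corollary \ref{notU} now contradicts $x\in\overline U$.
\end{proof}

\subsection{The invariant metric}

\begin{proposition}\label{all}
We have $U=M$. In particular, $G$ acts locally freely and preserves the metric $g_D$.
\end{proposition}
\begin{proof}
The centre of $G$ commutes with $B$, so it preserves $Y$. Since $K$ is compact modulo the centre, $GY=KY$ is a compact subset of $U$.

Let $U'$ be the open invariant set on which $D\ne0$ and $\beta$ is non-degenerate with $p$ negative directions. It contains $U$, because at a point of $U$ each of the $p$ factors contributes a negative direction. On $U'$ the group $G$ preserves $g_D$, and the normal bundle of the orbits is positive definite.

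Let $R$ be the image, under the exponential map of $g_D$, of the normal vectors of length at most $\delta$ at points of $GY$. For small $\delta>0$ this is a compact $G$-invariant subset of $U'$. It is a neighbourhood of $GY$ by the inverse function theorem. In the scale $g_D$, the form $\beta$ is a continuous equivariant map $R\to S^2\g^*$, so $R\subset U$ by (F1). The volume of $g_D$ restricts to a finite invariant measure on $R$. By the definition of $Y$, the interior of $R$ lies in $Y$. Thus $Y$ is open as well as closed, and $Y=M$.
\end{proof}

\begin{proposition}\label{full}
The group $\Conf(M)$ preserves $g_D$.
\end{proposition}
\begin{proof}
Let $\mathfrak c\supset\g$ be the Lie algebra of $\Conf(M)$, and let $\fm\subset\mathfrak c$ be a non-trivial irreducible $G$-submodule. For $X\in\fm$ write $X(x)=\varphi_x(X)(x)+X^\perp(x)$, where $\varphi_x(X)\in\g$ and $X^\perp$ is normal to the orbits. By (F1), the map $\varphi_x\in\Hom(\fm,\g)$ and the semidefinite form $g_D(X^\perp,X^\perp)(x)$ are $G$-invariant for every $x$. As $G$ has no compact factors, this form is zero, so $X^\perp=0$.

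By Schur's lemma, $\fm=\phi\,\fs_i$ for some $i$ and some smooth function $\phi$. For $0\ne Z\in\fs_i$ the tensor $\mathcal L_{\phi Z}\,g_D=2\,d\phi\odot Z^\flat$ has rank at most $2<n$ and is a multiple of $g_D$, so it vanishes. Since $Z$ has no zeros, $\phi$ is constant and $\fm=\fs_i$.

Hence $\mathfrak c=\g\oplus\mathfrak z$, where $\mathfrak z$ is the centralizer of $\g$. A non-compact simple subalgebra of $\mathfrak z$ would give a semisimple group of rank greater than $p$, contrary to Proposition \ref{exist}. So every non-compact simple subalgebra of $\mathfrak c$ lies in $\g$. Each conformal transformation therefore normalizes $\g$ and permutes the $\fs_i$, respecting their Killing forms. It preserves $D$, and hence $g_D$.
\end{proof}

Propositions \ref{exist}, \ref{all} and \ref{full} give the main result.

\begin{theorem}\label{main}
Let $M$ be a smooth closed connected pseudo-Riemannian manifold of signature $(p,q)$, with $1\le p\le q$ and $p+q\ge3$. Let $G$ be a connected semisimple Lie group without compact factors, of real rank at least $p$, which acts conformally and locally faithfully on $M$. Then at least one of the following holds.
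\begin{enumerate}
\item $M$ is conformally flat.
\item $G$ is locally isomorphic to $SL(2,\R)^p$, it acts locally freely, and $\Conf(M)$ preserves a smooth metric in the conformal class.
\end{enumerate}
\end{theorem}

Compact factors do not contribute to the real rank, so we obtain the following.

\begin{cor}
If $\Conf(M)$ is essential and contains a semisimple subgroup of real rank at least $p$, then $M$ is conformally flat. If $p\ge2$ and $\Conf(M)$ contains a simple subgroup of real rank at least $p$, then $M$ is conformally flat, whether or not $\Conf(M)$ is essential.
\end{cor}

\subsection{Summary and open questions}
Essential semisimple groups reach rank $p+1$ on the flat model. By Theorems \ref{sharp} and \ref{main}, the largest rank that they reach on a closed non-flat manifold is exactly $p-1$, provided that $p\ge2$ and $(p,q)\ne(3,3)$. The second alternative of Theorem \ref{main} cannot be dropped. It is realized by the product of $p$ compact quotients of $SL(2,\R)$, with their Killing metrics, and an arbitrary closed Riemannian manifold.

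We have not decided whether rank $2$ occurs on a non-flat manifold of signature $(3,3)$. It would also be interesting to describe the non-flat manifolds with an essential group of rank $p-1$, and in particular to know whether they must be locally conformal to plane waves, as the examples of Section \ref{ex} are. In that case \eqref{rel} allows two independent relations, and the curvature can have exponent zero even when $\lambda\ne0$.

\end{document}
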